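\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}

\begin{document}
\title{Pinched Symplectic Triples and HyperK\"ahler Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Hitchin showed that an almost hyper-Hermitian structure with closed
  K\"ahler forms is hyperK\"ahler.  We prove that on compact manifolds this
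  criterion is stable in the uniform norm.  If the three K\"ahler forms of a
  compact almost hyper-Hermitian $4n$-manifold are pointwise within
  $\eps(n)$ of closed forms, then the manifold carries a hyperK\"ahler
  metric.  No bound on torsion, curvature, volume or diameter is required,
  and there is no topological hypothesis.  This gives a pinched version of
  Donaldson's hypersymplectic conjecture in every dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Hitchin} Hitchin proved that an almost hyper-Hermitian structure
$(g,I_1,I_2,I_3)$ is hyperK\"ahler as soon as its three K\"ahler forms
$\omega_{I_a}$ are closed.  Mart\'\i n Cabrera \& Swann \cite{MCS} found the
linear relations between the tensors $\nabla\omega_{I_a}$ which lie behind
this result, and obtained many further criteria in terms of Gray-Hervella
classes.  In each of these, certain components of the intrinsic torsion are
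required to vanish exactly.

One may ask whether hyperK\"ahler manifolds are also characterised by an
\emph{open} condition on closed forms.  Let us say that a triple
$\omega=(\omega_1,\omega_2,\omega_3)$ of two-forms is \emph{$\eps$-pinched}
if there is an almost hyper-Hermitian structure for which
\[
  |\omega_a-\omega_{I_a}|_g\leqslant\eps,\qquad a=1,2,3,
\]
at every point.  In this paper we show that there is an $\eps(n)>0$ such
that \emph{every compact $4n$-manifold with a closed $\eps(n)$-pinched triple
admits a hyperK\"ahler metric}.  Moreover, the triple may be deformed to a
hyperK\"ahler one (Theorem~\ref{thm:main}).  The hypothesis allows the
torsion and curvature of $g$ to be arbitrarily large, and $g$ to be
arbitrarily collapsed.

In dimension four the question is part of Donaldson's conjecture on
hypersymplectic triples \cite{Donaldson}.  Fine \& Yao \cite{FY1,FY2} studied
this via the $G_2$-Laplacian flow and proved long-time existence for pinched
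initial data.  A proof of the full four-dimensional conjecture has recently
been announced in \cite{OAI}.  Our result is thus new for $n\geqslant2$.
Earlier existence theorems for special holonomy starting from approximate
solutions, such as those of Joyce \cite{Joyce} and, in dimension four,
Kapovitch \& Lott \cite{KL}, need bounds on curvature and on collapse.

As in \cite{FY2}, we use a flow which preserves pinching.  For $n\geqslant2$
there is no $G_2$-structure to supply the flow, the curvature obstructs a
maximum principle for the torsion, and the classification of possible bubbles
used in \cite{FY1} is not available.  Instead we make the cohomology classes
integral and show that no high curvature can then form.  The entropy methods
are adapted from Perelman \cite{Perelman}, Ni \cite{Ni}, Hein \& Naber
\cite{HN} and Bamler \cite{Bamler}, and from the semigroup calculus of
\cite{BGL}.  The use of a bounded weight to absorb errors is familiar from
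Kato bounds \cite{CMT}.  The use of integrality at small scales is suggested
by Donaldson \& Sun \cite{DS}.

After some linear algebra in \S\ref{sec:prelim}, the flow is constructed in
\S\ref{sec:flow} and its entropy is studied in \S\ref{sec:entropy}.  The
central estimate is Proposition~\ref{prop:reg}, which occupies
\S\ref{sec:reg}.  Convergence and the main theorem are proved in
\S\ref{sec:limit}.  We finish with some consequences and an open question.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $M$ is a compact connected manifold of dimension $m=4n$ without
boundary.  A triple is \emph{hyper-Hermitian} if $\omega_a=g(\cdot,I_a\cdot)$
for a metric $g$ and orthogonal almost complex structures with
$I_1I_2=I_3=-I_2I_1$.  Operations on triples act componentwise.  The letters
$c$ and $C$ denote positive constants depending only on $n$.  We write
$\Delta=\tr\nabla^2$, $\Delta_H=dd^*+d^*d$ and $\Box=\partial_t-\Delta$.

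\subsection{The Metric of a Triple}
Regard $\omega_a$ as the map $Y\mapsto\omega_a(\cdot,Y)$ and put
$v_a=\omega_a^{2n}/(2n)!$.  For a sufficiently pinched triple define a metric
$g=g(\omega)$ and a function $\kappa>0$ by
\begin{equation}\label{eq:g}
  g^{-1}=\kappa\,(\omega_2^{-1}\omega_1\omega_3^{-1}
  -\omega_3^{-1}\omega_1\omega_2^{-1}),\qquad
  2\kappa\vol_g^2=v_2v_3 .
\end{equation}
For a hyper-Hermitian triple this is the given metric, and $\kappa=\frac12$.

From now on all norms and derivatives refer to $g(\omega)$, and we put
$T=\nabla\omega$.  A prime on an algebraic function of $\omega$, as in $g'$,
denotes its derivative.  We write $A*B$ for a bilinear expression whose
coefficients are smooth equivariant functions of $\omega$.  The reason for
the choice \eqref{eq:g} is the following.

\begin{lemma}\label{lem:metric}
  {\rm(a)} There are endomorphisms $U_a,V_a$, depending smoothly and
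  equivariantly on $\omega$, with $g^{-1}\omega_a=[V_a,U_a]$.

  {\rm(b)} If $\omega$ is closed, the scalar curvature of $g$ has the form
  $T*T$.
\end{lemma}

\begin{proof}
  For (a), put $A_{ab}=\omega_a^{-1}\omega_b$.  Take $(V_a,U_a)$ to be
  $(\kappa A_{21},A_{31})$, $(\kappa A_{21},A_{32})$ and
  $(\kappa A_{23},A_{31})$ for $a=1,2,3$ respectively.

  For (b), let $\xi$ be a covector.  Up to sign,
  \[
    |\xi|^2\vol_g^2=\omega_1(v_2\omega_2^{-1}\xi,\,v_3\omega_3^{-1}\xi).
  \]
  Now $v_a\omega_a^{-1}\xi$ is determined by $\xi\wedge\omega_a^{2n-1}$ and
  is annihilated by $\xi$.  So the expression is unchanged when a triple
  $\xi\wedge\alpha$ is added to $\omega$.  Hence $k=g'(\xi\wedge\alpha)$
  satisfies $k(\xi,\xi)-|\xi|^2\tr k=0$, and the left-hand side is the symbol
  of the scalar curvature.  The second derivatives of a closed triple lie in
  the span of the tensors $\xi\otimes\xi\otimes(\xi\wedge\alpha)$, so they
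  make no contribution.  In normal coordinates what remains is $T*T$.
\end{proof}

\subsection{Two Algebraic Estimates}
At each point the hyper-Hermitian triples with metric $g(\omega)$ form a
compact orbit $O(m)/Sp(n)$.  Let $\bar\omega$ be the one nearest to $\omega$,
and put
\[
  w=|\omega-\bar\omega|^2 .
\]
This is a smooth invariant function of $\omega$ with $|w'|\leqslant C\sqrt w$.
An $\eps$-pinched triple has $w\leqslant C\eps^2$.

\begin{lemma}\label{lem:hitchin}
  If $\omega$ is closed and $w\leqslant c$, then
  $\sum_iw''(\nabla_i\omega,\nabla_i\omega)\geqslant c|T|^2$.
\end{lemma}

\begin{proof}
  The tensor $T$ has zero alternation and $g'(\nabla_i\omega)=0$.  By
  compactness it is enough to show that, when $w=0$, the form is positive
  definite on such tensors.  It is non-negative, and vanishes only if each
  $\nabla_i\omega$ is tangent to $O(m)/Sp(n)$.  In that case $T$ is the
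  derivative, at one point, of a hyper-Hermitian triple with $d\omega=0$
  there.  Hitchin's lemma is pointwise (cf.~\cite[\S4]{MCS}): the equation
  $d(\omega_2+i\omega_3)=0$ kills the Nijenhuis tensor of $I_1$, and then
  $d\omega_1=0$ gives $\nabla\omega_1=0$.  By symmetry $T=0$.
\end{proof}

The second estimate is of the kind that underlies the rigidity of
quaternionic K\"ahler metrics \cite{LeBrun}.

\begin{lemma}\label{lem:alg}
  There is a $c_0\in(0,\frac14)$ such that all real endomorphisms
  $A,B_1,B_2,B_3$ of $\mathbb H^n$ satisfy
  \begin{align*}
    -\sum\tr B_a^2\leqslant{}&(1-3c_0)\sum|B_a|^2
    +C\Bigl|\sum I_aB_a\Bigr|^2\\
    &+C\sum|B_a-B_a^t-A^tI_a-I_aA|^2 .
  \end{align*}
\end{lemma}

\begin{proof}
  We have $|B_a|^2+\tr B_a^2=\frac12|B_a+B_a^t|^2$.  So it suffices to show
  that $B=0$ whenever the $B_a$ are skew, $\sum I_aB_a=0$ and
  $2B_a=A^tI_a+I_aA$.  These conditions give $\sum I_aA^tI_a=3A$.  The map
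  $A\mapsto\sum I_aAI_a$ is $-3$ on $\mathfrak{gl}(n,\mathbb H)$ and $+1$ on
  its orthogonal complement, and both spaces are preserved by transposition.
  Thus the first component of $A$ is skew and the second is zero.  Hence
  $A\in\mathfrak{sp}(n)$ and $B=0$.
\end{proof}

\section{A Flow of Closed Triples}
\label{sec:flow}

\subsection{Evolution Equations}
We evolve closed triples by
\begin{equation}\label{eq:flow}
  \partial_t\omega=d\tau,\qquad \tau_a=-d^*\omega_a+\tr(U_a\nabla V_a).
\end{equation}
In coordinates, the first term of $\tau_k$ contains
$-g^{ij}\Gamma_{ik}^l\omega_{jl}$ and the second contains
$\tr(\Gamma_k[V,U])$.  These cancel by Lemma~\ref{lem:metric}(a).  With
$\Gamma=g^{ij}\Gamma^l_{ij}\partial_l$, we are left with
\begin{equation}\label{eq:coord}
  \tau_k=g^{ij}\partial_i\omega_{jk}-(\iota_\Gamma\omega)_k+\tr(U\partial_kV).
\end{equation}
As $\omega$ is closed, it follows that
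$d\tau=g^{ij}\partial_i\partial_j\omega-L_\Gamma\omega
+\partial\omega*\partial\omega$.  At the centre of normal coordinates
$\partial_i\Gamma_{ij}^l-\partial_j\Gamma_{ii}^l=-\Ric_j^l$, so
\begin{equation}\label{eq:heat}
  d\tau=\Delta\omega-\omega(\Ric\cdot,\cdot)-\omega(\cdot,\Ric\cdot)+T*T .
\end{equation}
Apply $g'$ and $w'$ to this equation, and define $p$ by
$\partial_t\vol=p\vol$.  For $w\leqslant c$, Lemmas \ref{lem:metric}(b)
and~\ref{lem:hitchin} give
\begin{equation}\label{eq:ricci}
  \partial_tg=-2\Ric+T*T,\qquad p=T*T,\qquad \Box w\leqslant-c|T|^2 .
\end{equation}
Since also $\partial_tg=g'(d\tau)$, and $\tau$ is linear in $T$, we have
\begin{equation}\label{eq:div}
  \Ric=\dv\Theta+T*T,\qquad |\Theta|\leqslant C|T| .
\end{equation}

Linearising \eqref{eq:coord} in the direction of a triple $\sigma$ yields
\begin{equation}\label{eq:lin}
  \tau'(\sigma)=-d^*\sigma-\iota_{X(\sigma)}\omega+d\ell(\sigma)+T*\sigma .
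\end{equation}
Here $\ell(\sigma)=\tr(U\,V'(\sigma))$, and $X(\sigma)$ is the metric trace
of the variation of the Levi-Civita connection.  Invariance under scaling and
under diffeomorphisms gives
\[
  \tau'(\omega)=0,\quad X(\omega)=0,\quad \tau'(L_Z\omega)=L_Z\tau,\quad
  X(L_Z\omega)=\Delta Z+\Ric Z .
\]
For a triple of one-forms $\alpha$ we put $\cD\alpha=d^*\alpha+\ell(d\alpha)$.

Short-time existence follows by DeTurck's method, as in \cite{BX}.  Write
$\omega=\omega^0+d\alpha$ and solve
$\partial_t\alpha=\tau+\iota_Z\omega-d\cD^0\alpha$ with $\alpha=0$ initially.
Here $Z=\tr_g(\nabla-\nabla^0)$, and the superscript refers to the initial
triple.  By \eqref{eq:lin} the linearisation at $\alpha=0$ has principal part
$-\Delta_H$.  Then pull back by the flow of $-Z$.

Let $D_t$ be the time derivative in evolving orthonormal frames.  Equation
\eqref{eq:heat} reads $(D_t-\Delta)\omega=T*T$.  Differentiating this and
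using \eqref{eq:ricci}, the tensor $Q=(\Rm,\nabla T,T\otimes T)$ satisfies
\[
  (D_t-\Delta)Q=Q*Q+T*\nabla Q .
\]
The Bernstein-Shi estimates therefore apply, as in \cite{LW}: if
$|Q|\leqslant r^{-2}$ for a time $r^2$, then at the end of that time
$|\nabla^jQ|\leqslant C_jr^{-2-j}$.  Let $r(t)$ be the largest
$r\leqslant1$ such that, at time $t$, we have $|Q|\leqslant r^{-2}$ and the
injectivity radius is at least~$r$.  The flow can be continued as long as
$r(t)$ is bounded below.

\subsection{Splitting of One-Forms}
The next lemma extracts from \eqref{eq:lin} heat equations in which only the
Ricci curvature appears.

\begin{lemma}\label{lem:split}
  Let $\alpha(t)$ be a family of triples of one-forms along the flow, and put
  $\zeta=\partial_t\alpha-\tau'(d\alpha)$.  Any splitting
  $\alpha=\beta+dh+\iota_Z\omega$ at one time extends to later times in such
  a way that
  \begin{align*}
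    \partial_t\beta&=-\Delta_H\beta+T*d\beta+\zeta,\\
    \partial_tZ&=\Delta Z+\Ric Z-X(d\alpha),\\
    \Box h&=\cD\alpha+T*Z .
  \end{align*}
  Moreover, $\cD(\iota_Z\omega)=T*Z$ and $\cD\tau=T*T$.
\end{lemma}

\begin{proof}
  We begin with the last two identities.  Modulo $T*Z$, we have
  $d^*\iota_Z\omega=\nabla^kZ^l\omega_{kl}$ and
  \[
    \ell(L_Z\omega)=\tr(U[V,\nabla Z])=-\tr(\nabla Z\,[V,U])
    =-\nabla^kZ^l\omega_{kl}.
  \]
  Modulo $T*T$, we have $d^*\tau=-\tr(U\Delta V)$.  By \eqref{eq:heat},
  $\ell(d\tau)=\tr(U\Delta V)+\tr(\Ric\,[V,U])$, and the last trace is zero
  since $[V,U]$ is skew.

  Now define $Z$ by the stated equation.  Define $h$ by
  $\Box h=\cD(\alpha-\iota_Z\omega)+\tau(Z)$, and $\beta$ by the splitting.
  Then $\partial_tZ=-X(d\beta)$ and $\partial_th=\cD\beta+\tau(Z)$.  Hence
  \begin{align*}
    \partial_t\beta&=\tau'(d\beta)+L_Z\tau+\zeta-d\partial_th
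    -\iota_{\partial_tZ}\omega-\iota_Zd\tau\\
    &=\tau'(d\beta)-d\cD\beta+\iota_{X(d\beta)}\omega+\zeta,
  \end{align*}
  and \eqref{eq:lin} gives the result.
\end{proof}

The Ricci terms in these equations cancel against $\partial_tg$ when we take
norms.  For example,
\begin{equation}\label{eq:norm}
  \Box|\beta|^2\leqslant-2|\nabla\beta|^2
  +C\bigl(|T||\beta||\nabla\beta|+|T|^2|\beta|^2\bigr)
  +2\langle\zeta,\beta\rangle .
\end{equation}
The same holds for $Z$, with $-X(d\alpha)$ in place of $\zeta$.  It also
holds for $du$, with $\zeta=0$, whenever $\Box u=0$.

\subsection{Preservation of Pinching}
From now on $\eps$ is a small constant, to be fixed in terms of $n$.  We
consider a solution on a maximal interval $[1,t_{\max})$ such that
\begin{equation}\label{eq:init}
  t_{\max}>2,\qquad w\leqslant\eps^2\ \text{ and }\ |T|\leqslant\eps
  \ \text{ at }t=1 .
\end{equation}
The first and last conditions can always be arranged by multiplying the
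initial triple by a large constant.

\begin{proposition}\label{prop:pinch}
  There is a splitting $\tau=\hat\beta+d\hat h+\iota_Y\omega$ with
  \[
    w+t|\hat\beta|^2+|\hat h|^2\leqslant C\eps^2,\qquad
    \int_1^{t_{\max}}\!\!\int_Mt\,|\nabla\hat\beta|^2\vol\,dt<\infty .
  \]
  At each time, every function $u$ satisfies the Hardy inequality
  \begin{equation}\label{eq:hardy}
    \int|T|^2u^2\leqslant C\eps^2\int\bigl(|\nabla u|^2+u^2/t\bigr).
  \end{equation}
\end{proposition}

\begin{proof}
  Apply Lemma~\ref{lem:split} to $\alpha=t\tau$, for which $\zeta=\tau$,
  starting from $h=0$ and $Z=0$.  Call the components $t\hat\beta$,
  $t\hat h$ and $tY$.  The splitting itself gives
  $|Y|\leqslant C(|T|+|\hat\beta|+|d\hat h|)$.  Using \eqref{eq:norm} and
  $\Box\hat h=T*T+T*Y-\hat h/t$, we find
  \begin{align*}
    \Box(t|\hat\beta|^2)&\leqslant-t|\nabla\hat\beta|^2-\tfrac12|\hat\beta|^2
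    +C|T|^2(1+t|\hat\beta|^2),\\
    \Box|\hat h|^2&\leqslant-2|d\hat h|^2
    +C|\hat h|\bigl(|T|^2+|\hat\beta|^2+|d\hat h|^2\bigr).
  \end{align*}
  Put $\Phi=C_1w+t|\hat\beta|^2+|\hat h|^2$ with $C_1$ large.  As long as
  $\Phi\leqslant c$, we have $\Box\Phi\leqslant-|T|^2-t|\nabla\hat\beta|^2$.
  So $\Phi\leqslant C\eps^2$ by the maximum principle.  As
  $|p\Phi|\leqslant|T|^2$, differentiating $\int\Phi\vol$ gives the integral
  bound.

  At a fixed time, $\partial_tw=w'(d\hat\beta)+Y(w)$.  Applying $\cD$ to the
  splitting gives $\Delta\hat h=\cD\hat\beta+T*T+T*Y$.  Thus
  \[
    \Delta(w+|\hat h|^2)\geqslant c\bigl(|T|^2+|d\hat h|^2\bigr)
    -C|\hat\beta|^2+\langle B,\nabla\hat\beta\rangle,
  \]
  where $|B|\leqslant C\eps$ and $|\nabla B|\leqslant C(|T|+|d\hat h|)$.
  Also $|\nabla(w+|\hat h|^2)|\leqslant C\eps(|T|+|d\hat h|)$.  Multiply by
  $u^2$, integrate the first and last terms by parts and use the
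  Cauchy-Schwarz inequality.  The result is
  $\int|T|^2u^2\leqslant C\int(\eps^2|\nabla u|^2+|\hat\beta|^2u^2)$.
\end{proof}

The weight $W=e^{w/\eps}$ now satisfies
\begin{equation}\label{eq:W}
  1\leqslant W\leqslant1+C\eps,\qquad|\nabla W|\leqslant C|T|,\qquad
  \Box W\leqslant-c\,\eps^{-1}|T|^2 .
\end{equation}
So whenever \eqref{eq:norm} holds, we have
\begin{equation}\label{eq:Wnorm}
  \Box(W|\beta|^2)\leqslant-(2-C\eps)|\nabla\beta|^2
  -c\,\eps^{-1}|T|^2|\beta|^2+C|\zeta||\beta| .
\end{equation}

\section{Entropy}
\label{sec:entropy}

Fix $t_0\geqslant2$ and a point $x$, and write $t=t_0-s$ with
$0<s\leqslant\eps^2$.  Let $K=e^{-f}$ be the conjugate heat kernel based at
$(x,t_0)$, so that $\partial_sK=\Delta K+pK$.  The probability measures
$\nu_s=K\vol$ satisfy
\[
  \frac d{dt}\int u\,d\nu=\int\Box u\,d\nu
\]
for every function $u$.  In particular, \eqref{eq:W} gives
$\iint|T|^2\,d\nu\,ds\leqslant C\eps^2$.  Put
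\[
  S(x,s)=\int f\,d\nu_s,\qquad N=S-\tfrac m2\log(4\pi es),\qquad
  \cI_\nu=\int|\nabla f|^2\,d\nu_s .
\]
Then $N$ is the Nash entropy.  Since $\partial_sS=\cI_\nu-\int p\,d\nu$,
\begin{equation}\label{eq:S}
  S(s)-S(s')=\int_{s'}^s\cI_\nu\,d\sigma+O(\eps^2),\qquad s'<s .
\end{equation}

We have no control of $\nabla p$, so we shall also use the fundamental
solution $H=e^{-\varphi}$ of $\partial_sH=\Delta H$ based at $(x,t_0)$.  With
$b=\log(K/H)$, set
\[
  \cE(s)=\int\bigl|s\nabla^2\varphi-\tfrac12g\bigr|^2H\vol
  +s\int\bigl(|\nabla b|^2+|T|^2\bigr)\,d\nu_s .
\]
This measures how far $M$ is from a hyperK\"ahler cone with vertex $x$ at the
length scale~$\sqrt s$.

\subsection{Approximate Monotonicity}
For any positive function $H=e^{-\varphi}$ put $\cI=\int|\nabla\varphi|^2H$
and $\cJ=\int|\nabla^2\varphi|^2H$.  From
$\int|\nabla\varphi|^4H=\int\dv(|\nabla\varphi|^2\nabla\varphi)H$ we get
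\begin{equation}\label{eq:four}
  \int|\nabla\varphi|^4H\leqslant C\cJ .
\end{equation}
Apply \eqref{eq:hardy} to $|\nabla\varphi|\sqrt H$, and integrate
\eqref{eq:div} by parts.  This gives
\begin{equation}\label{eq:ric}
  \Bigl|\int\Ric(\nabla\varphi,\nabla\varphi)H\Bigr|
  +\int|T|^2|\nabla\varphi|^2H\leqslant C\eps(\cJ+\cI/t).
\end{equation}

\begin{proposition}\label{prop:entropy}
  Let $s'<s\leqslant\eps^2$ and $E=\sqrt\eps\,(1+\log(s/s'))$.  Then
  \begin{enumerate}
  \item[{\rm(i)}] $N(s)\leqslant N(s')+CE$,
  \item[{\rm(ii)}] $\int_{s'}^s\cE\,d\sigma/\sigma\leqslant N(s')-N(s)+C+CE$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  We first compare the two kernels.  Note that $b\to0$ uniformly as $s\to0$,
  and that $(\partial_s-\Delta)(K^2/H)\leqslant2pK^2/H$.  By \eqref{eq:W},
  the integral $\int HW$ increases with $s$, whereas $\int H/W$ and
  $\int K^2/(HW)$ decrease.  Therefore
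  \begin{equation}\label{eq:KH}
    \int H=1+O(\eps),\qquad \int(K-H)^2/H\leqslant C\eps .
  \end{equation}
  Also $\partial_s\int b\,d\nu=\int(p-|\nabla b|^2)\,d\nu$, and
  $\int b\,d\nu\geqslant-\log\int H$ by Jensen's inequality.  So
  $\iint|\nabla b|^2\,d\nu\,ds\leqslant C\eps$.

  The Bochner formula and \eqref{eq:ric} give
  \begin{align*}
    \partial_s\cI&=-2\cJ-\int\bigl(4\Ric+T*T\bigr)
    (\nabla\varphi,\nabla\varphi)H\\
    &\leqslant-(2-C\eps)\cJ+C\eps\,\cI/s .
  \end{align*}
  Since $\cI=\int H\Delta\varphi$, we have $\cI^2\leqslant m\cJ\int H$.
  Integrating the resulting inequality for $1/(s\cI)$ shows that
  $s\cI\leqslant\frac m2+C\eps$.  The first term of $\cE$ is
  $\cE_0=s^2\cJ-s\cI+\frac m4\int H$, so we also obtain
  \begin{equation}\label{eq:E0}
    \cE_0\leqslant\bigl(\tfrac m2-s\cI\bigr)-s\,\partial_s(s\cI)+C\eps .
  \end{equation}
  In particular $\int_{s/e}^s\sigma\cJ\,d\sigma\leqslant C$.  Now
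  $\nabla f=\nabla\varphi-\nabla b$, and by \eqref{eq:four} and
  \eqref{eq:KH},
  \[
    \Bigl|\int|\nabla\varphi|^2\,d\nu-\cI\Bigr|\leqslant C\sqrt{\eps\cJ}.
  \]
  Hence $\int_{s/e}^s|\cI_\nu-\cI|\,d\sigma\leqslant C\sqrt\eps$.  From
  \eqref{eq:S} we conclude that
  \[
    N(s')-N(s)=\int_{s'}^s\bigl(\tfrac m2-\sigma\cI\bigr)
    \frac{d\sigma}\sigma+O(E).
  \]
  Part (i) follows.  Part (ii) follows on integrating \eqref{eq:E0}.
\end{proof}

\subsection{One-Forms at Conical Scales}
Here and in \S\ref{sec:reg}, $\|\cdot\|$ is the norm of $L^2(\nu_s)$.  We
write $y_-=\max(-y,0)$, and $c_0$ is the constant of Lemma~\ref{lem:alg}.

\begin{lemma}\label{lem:poincare}
  There is a $\delta_0=\delta_0(n)>0$ with the following property for small
  $\eps$.  Suppose that $\cE(s)\leqslant\delta_0$, and that $\beta$ is a
  triple of one-forms with $d^*(WK\beta)=0$.  Then either
  $\|\beta\|^2\leqslant s\|\nabla\beta\|^2$ or
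  \[
    (1-c_0)\|\beta\|^2\leqslant
    2s\int\Bigl(\sum_a\nabla_i\beta_{aj}\nabla_j\beta_{ai}\Bigr)_-d\nu_s .
  \]
\end{lemma}

\begin{proof}
  Rescale so that $s=1$, and suppose that $\|\nabla\beta\|\leqslant\|\beta\|=1$.
  We first show that $|\beta|^2$ has small tails.

  Let $1<q<2$ and let $u=e^\psi$ satisfy $\Box u=0$.  The function
  $G=u^q|\nabla\psi|^2$ has
  \[
    \Box G\leqslant-u^q\bigl(2|\nabla^2\psi|^2
    +4(q-1)\nabla^2\psi(\nabla\psi,\nabla\psi)
    +q(q-1)|\nabla\psi|^4\bigr)+C|T|^2G .
  \]
  The expression in brackets is positive definite, so
  $\Box G\leqslant-c_q|\nabla G|^2/G+C|T|^2G$.  By \eqref{eq:W},
  $\Box(WG)\leqslant0$ once $\eps$ is small in terms of $q$.  Also
  $\Box u^q=-q(q-1)G$.  Taking $u=v^{2/q}$ at $s=1$ and integrating, we
  obtain Beckner's inequality
  \[
    \|v\|^2\leqslant\|v\|_{L^{2/q}(\nu)}^2+8(q-1)\|\nabla v\|^2 .
  \]
  For $v=\max(|\beta|-R,0)$ the set $\{v>0\}$ has measure at most $R^{-2}$.
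  Hence $\|v\|^2\leqslant R^{-2(q-1)}+8(q-1)$.  Thus for any $\delta'>0$ we
  may choose $q$, and then $R$, so that
  $\int_{|\beta|>2R}|\beta|^2\,d\nu\leqslant\delta'$.

  Take a function $0\leqslant\chi\leqslant1$ which equals $1$ on $[0,2R]$,
  vanishes beyond some $R'=R'(\delta')$ and has $|y\chi'(y)|\leqslant\delta'$.
  Put $\xi=\chi(|\beta|)\beta_a$, and write
  $\dv_\varphi=\dv-\langle\nabla\varphi,\cdot\rangle$.  We integrate the
  identity
  \[
    \dv_\varphi\bigl(\nabla_\xi\xi-(\dv_\varphi\xi)\xi\bigr)
    =\nabla_i\xi_j\nabla_j\xi_i+(\Ric+\nabla^2\varphi)(\xi,\xi)
    -(\dv_\varphi\xi)^2
  \]
  against $W\nu$.  The divergence for this measure is
  $\dv_\varphi+\langle z,\cdot\rangle$, where $z=\nabla(b+\log W)$ has
  $\|z\|^2\leqslant C\delta_0$.  As $|\xi|\leqslant R'$, the left-hand side
  contributes at most $C(R')\sqrt{\delta_0}$ in absolute value.  So does
  $\nabla^2\varphi-\frac12g$, by \eqref{eq:KH}.  So does the Ricci term,
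  after \eqref{eq:div} is integrated by parts, since
  $\|T\|^2\leqslant\delta_0$ and $\|\nabla\varphi\|\leqslant C$.

  Finally, the hypothesis on $\beta$ gives
  $\dv_\varphi\xi=\langle\nabla\chi,\beta_a\rangle-\langle z,\xi\rangle$, and
  $|\nabla\chi||\beta|\leqslant\delta'|\nabla\beta|$.  Summing over $a$ we
  get
  \[
    \tfrac12\leqslant
    -\int\chi^2\sum_a\nabla_i\beta_{aj}\nabla_j\beta_{ai}\,d\nu
    +C(\delta'+\eps)+C(R')\sqrt{\delta_0}.
  \]
  It remains to choose $\delta'$, and then $\delta_0$, small.
\end{proof}

\section{Integral Triples}
\label{sec:reg}

We now assume in addition that the classes $[\omega_a]$, which the flow
preserves, are integral.  The next result says that curvature can be large
only if $M$ is very collapsed at a fixed scale.

\begin{proposition}\label{prop:reg}
  If $\eps=\eps(n)$ is small enough, there are $\delta,r_0>0$ with the
  following property.  Suppose that $t_0\geqslant2$ and that
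  $r=r(t_0)\leqslant r_0$ is the minimum of $r(\cdot)$ on $[1,t_0]$.  Then
  \[
    \min_xS(x,\eps^2)\leqslant-\delta\,|\log r| .
  \]
\end{proposition}

The proof takes up this section.  Constants $\delta_1$, $\delta$, $\gamma_0$,
$L^{-1}$, $\eps$, $r_0$ will be chosen in this order, each small in terms of
$n$ and its predecessors.  Suppose that the conclusion fails.  Then
Proposition~\ref{prop:entropy}(i) gives
\begin{equation}\label{eq:lower}
  N(x,s)\geqslant-2\delta|\log r|\qquad
  \text{for all $x$ and $r^2\leqslant s\leqslant\eps^2$.}
\end{equation}
We shall find a scale at which the entropy decreases at a definite rate.
Integrality will then provide an approximate homothety, which shows that the
entropy is nearly constant there.

\subsection{Choice of a Point and a Scale}
Put $\bar N(x,s)=\int_s^{es}N(x,\sigma)\,d\sigma/\sigma$.

\begin{lemma}\label{lem:gap}
  There are $c_1,\theta\in(0,1)$, depending only on $n$, such that
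  $\min\bar N(\cdot,r^2)\leqslant-2c_1$ and
  $\min\bar N(\cdot,\theta r^2)\geqslant-c_1$.
\end{lemma}

\begin{proof}
  Rescale so that $r=1$.  The flow then has bounded geometry to all orders
  for $0\leqslant s\leqslant3$.  At $s=0$ there is a point $x$ where either
  $|Q|=1$ or the injectivity radius is $1$.

  If the first assertion fails for arbitrarily small $c_1$ and $\eps$, take a
  smooth pointed limit at $x$.  The entropies converge, by the Gaussian
  bounds for bounded geometry.  The limit has $w=0$, so $T=0$ and it is a
  static Ricci-flat manifold.  It also has $\bar N(x,1)\geqslant0$.  But on
  a complete manifold with $\Ric\geqslant0$, the entropy $N$ is
  non-increasing from $N(0)=0$, and it vanishes for some $s>0$ only on
  $\mathbb R^m$ \cite{Ni}.  This contradicts the choice of $x$.

  The second assertion holds for small $\theta$, since bounded geometry
  implies that $N\to0$ uniformly as $s\to0$.
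\end{proof}

Put $s_1=r^{8\delta}$ and $s_2=s_1^4$, and require
$\delta_1|\log\theta|<c_1$.  Let $(x,s_*)$ minimise $\bar N+\delta_1\log s$
on $M\times[\theta r^2,s_2]$.  Compare the minimum with the least value at
$s=r^2$.  Lemma~\ref{lem:gap} shows that $s_*>\theta r^2$, and
\eqref{eq:lower} shows that $s_*<r$ when $2\delta<\delta_1$.  The minimum is
thus interior, and
\begin{equation}\label{eq:crit}
  \int_{s_*}^{es_*}\nabla_xS\,\frac{ds}s=0,\qquad
  S(es_*)-S(s_*)=\tfrac m2-\delta_1 .
\end{equation}

All kernels are now based at this $x$.  Call $s$ \emph{good} if
$\cE(s)\leqslant\delta_0$, and \emph{bad} otherwise.  For
$s_*\leqslant s\leqslant s_2$, minimality gives
$\bar N(s_*)-\bar N(s)\leqslant\delta_1\log(s/s_*)$.  Also
$|N-\bar N|\leqslant C$, by \eqref{eq:S} and
Proposition~\ref{prop:entropy}(i).  So part~(ii) of that proposition implies
\begin{equation}\label{eq:bad}
  \int_{[s_*,s]\cap\,\text{bad}}\frac{d\sigma}\sigma
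  \leqslant C+C\delta_1\log(s/s_*).
\end{equation}

\subsection{Primitives}
We call a tensor \emph{negligible} if its norm in $L^2(\nu_s)$ is at most
$r^{10}$ for all $s\leqslant s_2$.

\begin{lemma}\label{lem:prim}
  For $0\leqslant s\leqslant s_2$ there is a triple of one-forms $\lambda$ on
  $M$ such that
  \[
    d\lambda-\omega,\qquad X(d\lambda),\qquad
    \partial_t\lambda-\tau'(d\lambda)-\tau
  \]
  are negligible.  At $s=s_2$ we have $|\lambda|^2\leqslant Cs_1^{-3}$.
\end{lemma}

\begin{proof}
  Fix $a$.  Let $P\to M$ be an $\mathbb R/\mathbb Z$-bundle with connections
  $\eta(t)$ such that $d\eta=\omega_a$ and $\partial_t\eta=\tau_a$.  Give $P$
  the metric $g+\eta^2$.  Its Ricci tensor and time derivative differ from
  those of $g$ by $O(1+|T|)$.

  Replace $|T|$ by $1+|T|$ and $W$ by $W+s/\eps$.  Then the bounds on
  $\partial_tg+2\Ric$ and $p$ in \eqref{eq:ricci}, together with
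  \eqref{eq:div} and \eqref{eq:W}, hold on $P$ for $s\leqslant\eps^2$.  So
  does \eqref{eq:hardy} with $s$ in place of $t$, as one sees by applying it
  to the fibrewise $L^2$-norm of a function.  Nothing else was used to prove
  \eqref{eq:S} and Proposition~\ref{prop:entropy}, which are therefore valid
  on $P$, with $m+1$ in place of $m$.

  Base the kernel of $P$ at a point $\tilde x$ over $x$.  It has the form
  $K\rho$, where $\rho$ is a probability density on each fibre.  The
  curvature of $P$ is at most $Cr^{-2}$, so $N_P(r^2)\leqslant C$.  Hence
  $N_P(s)\leqslant\delta|\log r|$ for $s\geqslant r^2$.  For
  $s\in[s_1,2s_1]$, \eqref{eq:lower} now gives
  \[
    \int\Bigl(\int_{\text{fibre}}\rho\log\rho\Bigr)d\nu_s
    =N-N_P-\tfrac12\log(4\pi es)\geqslant\delta|\log r|-C\geqslant1 .
  \]
  By \eqref{eq:S} and Proposition~\ref{prop:entropy}(i) on $P$, we may choose
  $s$ in this interval so that $j=\int_{\text{fibre}}\dot\rho^2/\rho$ has
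  $\int j\,d\nu_s\leqslant C/s_1$.  The Fourier coefficients of $\rho$ satisfy
  $|\rho_k|\leqslant\sqrt j/(2\pi|k|)$.  So for any $k_0$,
  \[
    \int_{\text{fibre}}\rho\log\rho
    \leqslant\log\Bigl(1+\sum_{k\ne0}|\rho_k|^2\Bigr)
    \leqslant2\sum_{k=1}^{k_0}|\rho_k|+\sqrt{j/k_0}.
  \]
  Taking $k_0$ to be a large multiple of $1/s_1$, we find a $k\geqslant1$
  with $\int|\rho_k|\,d\nu_s\geqslant cs_1$.  Consequently there is a
  solution of $\Box u=0$ on $P$, starting at this time and of weight $k$
  under the circle action, with
  \[
    |u|\leqslant1,\qquad u_0:=u(\tilde x,t_0)\geqslant cs_1 .
  \]

  By \eqref{eq:Wnorm}, $(s_1-s)W|\nabla u|^2+|u|^2$ is a subsolution.  So
  $|\nabla u|^2\leqslant C/s_1$ for $s\leqslant s_1/2$.  It follows that
  $\int e^{-z\operatorname{Re}u}K\rho\leqslant\exp(-zu_0+Cz^2s/s_1)$ for all
  $z>0$.  Optimising in $z$ gives
  \begin{equation}\label{eq:tail}
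    \nu_s\{|u|\leqslant u_0/2\}\leqslant\exp(-cs_1^3/s)
    \leqslant\exp(-c\,r^{-8\delta}),\qquad s\leqslant s_2 .
  \end{equation}

  Let $\chi$ be a cut-off function of $|u|/u_0$, equal to $0$ below $\frac14$
  and to $1$ above $\frac12$.  The form
  $\lambda_a=\chi\,(\eta-d\arg u/2\pi k)$ descends to $M$ and has the required
  size.  Where $|u|>u_0/2$ it satisfies $d\lambda_a=\omega_a$ and
  $\partial_t\lambda_a=\tau_a-d(\chi\,\partial_t\arg u/2\pi k)$.  Remove the
  last term by adding a family of exact forms which vanishes at $s=s_2$.

  Since $X(\omega)=0=\tau'(\omega)$, the three errors are now supported in
  the union of three sets as in \eqref{eq:tail}.  They are bounded by
  $r^{-C}$, by parabolic estimates at scale $r$.  Hence they are negligible.
\end{proof}

\subsection{An Approximate Homothety}
A splitting $\lambda=\beta+dh+\iota_Z\omega$ has
$d\beta=\omega-L_Z\omega$, up to a negligible term.  So $Z$ is close to a
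homothety when $\beta$ is small.

\begin{lemma}\label{lem:homothety}
  At $s=es_*$ there is a splitting of $\lambda$ with
  $\|\beta\|^2\leqslant C(L^{-c}+\eps)s_*$.
\end{lemma}

\begin{proof}
  We shall twice meet a function $y\geqslant0$ which satisfies
  \begin{equation}\label{eq:ode}
    sy'\geqslant cy-B\ \text{ at good $s$},\qquad
    sy'\geqslant-2y-B\ \text{ at bad $s$},
  \end{equation}
  for a constant $B$.  For $\delta_1$ small and
  $s_*\leqslant s'\leqslant s''\leqslant s_2$, integration using
  \eqref{eq:bad} gives
  \begin{equation}\label{eq:gronwall}
    y(s')\leqslant C(s'/s_*)^{C\delta_1}
    \bigl((s'/s'')^{c/2}\,y(s'')+B\bigr).
  \end{equation}

  First let $\cA_0(s)$ be the minimum of $\int W|\beta|^2\,d\nu_s$ over
  splittings with $Z=0$.  The minimiser solves the linear elliptic equation
  $d^*(WK\beta)=0$ and depends smoothly on $s$.  Evolve it by
  Lemma~\ref{lem:split} and use $\beta+\iota_Z\omega$ as a competitor at
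  slightly later times.  Initially $\partial_tZ$ is negligible, and
  $\zeta=\tau$ up to a negligible term.  In \eqref{eq:Wnorm} we have
  $C|\tau||\beta|\leqslant\frac12c\,\eps^{-1}|T|^2|\beta|^2+C\eps$.  Therefore
  \[
    s\cA_0'\geqslant(2-C\eps)s\|\nabla\beta\|^2-\eps\cA_0-C\eps s .
  \]
  Now $-\nabla_i\beta_{aj}\nabla_j\beta_{ai}\leqslant C|d\lambda|^2$.  At good
  scales Lemma~\ref{lem:poincare} thus gives
  $\|\beta\|^2\leqslant s\|\nabla\beta\|^2+Cs$.  So $y=\cA_0/s$ satisfies
  \eqref{eq:ode} with $B=C$.

  Put $s_3=Ls_*\leqslant Lr$.  We have $y(s_2)\leqslant Cr^{-56\delta}$ and
  $s_3/s_2\leqslant Lr^{1-32\delta}$.  For small $\delta$ and $r_0$,
  \eqref{eq:gronwall} gives
  \begin{equation}\label{eq:tier}
    \cA_0(s_3)\leqslant CL^{C\delta_1}s_3 .
  \end{equation}

  Next, for $s_*\leqslant s\leqslant s_3$, put $\gamma=\gamma_0(s/s_3)^2$.
  Let $\cA(s)\leqslant\cA_0(s)$ be the minimum of
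  $\int W(|\beta|^2+\gamma|Z|^2)\,d\nu_s$ over all splittings.  The minimiser
  satisfies
  \[
    d^*(WK\beta)=0,\qquad \sum_ag^{-1}\omega_a\beta_a^\sharp=\gamma Z .
  \]
  Evolving it and using \eqref{eq:Wnorm} for both $\beta$ and $Z$, we get
  \begin{equation}\label{eq:A}
    \begin{split}
      s\cA'\geqslant{}&(2-C\eps)s\bigl(\|\nabla\beta\|^2
      +\gamma\|\nabla Z\|^2\bigr)+2\gamma\|Z\|^2\\
      &+\frac{cs}\eps\int|T|^2\bigl(|\beta|^2+\gamma|Z|^2\bigr)d\nu
      -\eps\cA-C\eps s .
    \end{split}
  \end{equation}

  Apply Lemma~\ref{lem:alg} to the structure $\bar\omega$, with
  $B_a=\nabla\beta_a^\sharp$ and $A=\nabla Z-\frac12$.  Differentiating the
  second equation for the minimiser gives
  \[
    \Bigl|\sum I_aB_a\Bigr|\leqslant
    C\bigl(\gamma|\nabla Z|+|T||\beta|+\eps|\nabla\beta|\bigr).
  \]
  The relation $d\beta=d\lambda-L_Z\omega$ gives
  \[
    |B_a-B_a^t-A^tI_a-I_aA|\leqslant
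    C\bigl(\eps+\eps|\nabla Z|+|T||Z|+|d\lambda-\omega|\bigr).
  \]
  So at good scales either alternative of Lemma~\ref{lem:poincare} implies
  \begin{align*}
    \|\beta\|^2\leqslant{}&2(1-c_0)s\|\nabla\beta\|^2
    +Cs(\gamma^2+\eps^2)\|\nabla Z\|^2\\
    &+Cs\int|T|^2\bigl(|\beta|^2+|Z|^2\bigr)d\nu+C\eps s .
  \end{align*}
  Take $\gamma_0$ small and $\eps$ much smaller than $\gamma_0L^{-2}$.  Then
  the second and third terms are absorbed in \eqref{eq:A}, and
  $s\cA'\geqslant(1+c)\cA-C\eps s$.  Thus $y=\cA/s$ satisfies \eqref{eq:ode}
  with $B=C\eps$.  By \eqref{eq:gronwall} and \eqref{eq:tier},
  $y(es_*)\leqslant C(L^{C\delta_1-c/2}+\eps)$.  For small $\delta_1$ this is
  the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
  Put $\delta_2^2=L^{-c}+\eps$.  Evolve the splitting of
  Lemma~\ref{lem:homothety} up to time $t_0$ by Lemma~\ref{lem:split}.  The
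  tensor $k=g-L_Zg$ equals $g'(d\beta)$ up to a negligible term.  So
  \eqref{eq:Wnorm} gives
  \begin{equation}\label{eq:k}
    \int_0^{es_*}\|k\|^2\,ds\leqslant C\delta_2^2s_* .
  \end{equation}

  Fix $s\in[s_*,es_*]$ and solve $\Box u=0$ with $u=f$ at time $t_0-s$.
  Since $\int\nabla_xK=0$, we have $\nabla u(x,t_0)=\nabla_xS(x,s)$.  By
  \eqref{eq:Wnorm},
  \[
    \|\nabla u\|^2\leqslant2\cI_\nu(s),\qquad
    \int_0^s\|\nabla^2u\|^2\,d\sigma
    \leqslant\bigl(\tfrac12+C\eps\bigr)\cI_\nu(s).
  \]
  A direct computation shows that
  \[
    \Box(Zu)=-\Delta u+\langle k,\nabla^2u\rangle
    +\langle\partial_tZ-\Delta Z-\Ric Z,\nabla u\rangle ,
  \]
  and the last vector field is negligible.  At time $t_0-s$ we have
  \[
    \int Zu\,d\nu=\int\dv Z\,d\nu=\tfrac m2-\tfrac12\int\tr k\,d\nu .
  \]
  Integrate in time, and write $Z_0=Z(x,t_0)$.  Since
  $(\Delta u)^2\leqslant m|\nabla^2u|^2$, we obtain
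  \begin{align*}
    \tfrac m2&\leqslant\langle Z_0,\nabla_xS\rangle
    +\sqrt{\tfrac m2\,s\cI_\nu}+C\|k\|+C\delta_2(1+s\cI_\nu)\\
    &\leqslant\langle Z_0,\nabla_xS\rangle+\tfrac m4+\tfrac12s\cI_\nu
    +C\|k\|+C\delta_2(1+s\cI_\nu).
  \end{align*}

  Now integrate against $ds/s$ over $[s_*,es_*]$.  By \eqref{eq:crit} the
  first term drops out.  By \eqref{eq:crit} and \eqref{eq:S},
  $\int\cI_\nu\,ds=\frac m2-\delta_1+O(\eps^2)$.  Together with \eqref{eq:k}
  this gives $\delta_1\leqslant C\delta_2$.  For $L$ large and $\eps$ small we
  have a contradiction.
\end{proof}

\section{HyperK\"ahler Limits}
\label{sec:limit}

We continue with an integral solution satisfying \eqref{eq:init}.  Norms
$\|\cdot\|$ now refer to $L^2(\vol)$, and constants $C'$ may depend on the
solution.  The total volume stays within a factor $1+C\eps$ of the constant
$|\int v_1|$.

\begin{lemma}
  The solution exists for all time.
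\end{lemma}

\begin{proof}
  Suppose that $t_{\max}<\infty$.  The flow is smooth on the compact interval
  $[1,t_{\max}-\eps^2/2]$.  So the heat kernel with pole at time $t_0-\eps^2$
  is at most $C'$ at time $t_0-\eps^2/2$, uniformly in $t_0<t_{\max}$.  By the
  maximum principle the same is true at time $t_0$.  Hence
  $S(x,\eps^2)\geqslant-\log C'$.  Proposition~\ref{prop:reg} then bounds
  $r(t)$ from below, and the flow extends.
\end{proof}

To prove convergence we follow two eigenvalues.  Both are invariant under
diffeomorphisms, so in differentiating them we may replace $\partial_t\omega$
by $d\hat\beta$.  They are locally Lipschitz in $t$, and almost everywhere
their derivative is that of the Rayleigh quotient at a minimiser.  By
Proposition~\ref{prop:pinch},
\begin{equation}\label{eq:length}
  \int_1^t\|\nabla\hat\beta\|\,dt\leqslant C'\sqrt{\log t}.
\end{equation}

\begin{lemma}\label{lem:subpoly}
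  As $t\to\infty$, both $1/r(t)$ and the diameter are at most $t^{o(1)}$.
  For each $j$ we have $|\nabla^jT|\leqslant t^{-1/2+o(1)}$.
\end{lemma}

\begin{proof}
  Let $\mu$ be the first positive eigenvalue on functions, with eigenfunction
  $u$ of unit norm.  For $k=g'(d\hat\beta)$,
  \begin{equation}\label{eq:mu}
    \mu'=\int\Bigl(-k(\nabla u,\nabla u)
    +\tfrac12\tr k\,(|\nabla u|^2-\mu u^2)\Bigr).
  \end{equation}
  The Bochner formula, \eqref{eq:div} and \eqref{eq:hardy} give
  $\|\nabla^2u\|^2\leqslant C(\mu^2+\eps^2\mu/t)$.  Integrate \eqref{eq:mu}
  by parts, and use \eqref{eq:hardy} and
  $|\hat\beta|\leqslant C\eps/\sqrt t$.  We find
  \[
    (\mu^{-1/2})'\leqslant C\eps/\sqrt t+C\eps^2\mu^{-1/2}/t .
  \]
  Hence $\mu\geqslant c/(\eps^2t)$ for all large $t$.

  Freeze such a time, and let a probability density $H$ evolve by the heat
  equation of the fixed metric $g(t)$.  We have $\cJ\geqslant\cI^2/m$.  By
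  \eqref{eq:four}, also $\cJ\geqslant c\|\Delta\sqrt H\|^2\geqslant c\mu\cI$.
  So the Bochner formula and \eqref{eq:ric} show that $\cI$ decreases at a
  rate of at least $c\,\cI(\cI+\mu)$.  The integral $\int H\log H$ decreases
  at the rate $\cI$, with limit $-\log\Vol(M)$.  Thus every probability
  density satisfies
  \begin{equation}\label{eq:lsi}
    \int H\log H+\log\Vol(M)\leqslant C\log(1+\cI/\mu).
  \end{equation}

  By Jensen's inequality, \eqref{eq:lsi} implies a Nash inequality for the
  operator $\Delta/\mu$ and the normalised volume, with constants depending
  only on $n$.  So $e^{\Delta/\mu}$ is uniformly bounded from $L^2$ to
  $L^\infty$ \cite[Chapter~6]{BGL}, and $|u|\leqslant C'$.  Then
  \[
    \int|\nabla u|^4\leqslant C\max u^2\,\|\nabla^2u\|^2\leqslant C'\mu^2 ,
  \]
  and \eqref{eq:mu} gives $|\mu'|\leqslant C'\mu\|\nabla\hat\beta\|$.  By
  \eqref{eq:length}, $1/\mu\leqslant t^{o(1)}$.

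  For any base point, \eqref{eq:S} and Proposition~\ref{prop:entropy}(i)
  provide an $s\in[\eps^2/2,\eps^2]$ with $\cI_\nu\leqslant C/\eps^2$.
  Applying \eqref{eq:lsi} to $K$ at this $s$, we get
  $S(x,\eps^2)\geqslant-o(\log t_0)$.  Proposition~\ref{prop:reg} now yields
  $1/r(t)\leqslant t^{o(1)}$.  As the volume is bounded, the diameter bound
  follows.

  Finally, \eqref{eq:hardy} with $u=1$ gives $\|T\|^2\leqslant C'/t$.  Each
  derivative of $T$ is at most $t^{o(1)}$, so interpolation on balls of radius
  $r(t)$ gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:spectral}
  For large $t$, every exact two-form $F$ satisfies
  $\|d^*F\|^2\geqslant t^{-1/5}\|F\|^2$.
\end{lemma}

\begin{proof}
  Write $F_+$ for the component of $F$ orthogonal to the subbundle
  $\mathfrak{sp}(n)\subset\Lambda^2T^*M$ defined by $\bar\omega$.  Elements of
  $\mathfrak{sp}(n)$ are primitive $(1,1)$-forms.  So the quadratic form
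  $F\wedge F\wedge\omega_1^{2n-2}$ is uniformly definite on this subbundle.
  Its integral vanishes for exact $F$, and hence $\|F\|\leqslant C\|F_+\|$.

  Let $\mu_+$ be the infimum of
  $\|(d\alpha)_+\|^2/\operatorname{dist}(\alpha,\ker d)^2$ over non-closed
  one-forms.  It is at most the first eigenvalue of $\Delta_H$ on exact
  two-forms, so it suffices to bound $\mu_+$ below.  The infimum is attained
  by a coexact $\alpha$ of unit norm, and $F=d\alpha$ satisfies
  \[
    dF=0,\qquad d^*F_+=\mu_+\alpha .
  \]
  This system has injective symbol, since $\mathfrak{sp}(n)$ contains no
  non-zero decomposable form.

  Suppose that $\mu_+\leqslant t^{-1/10}$.  By Lemma~\ref{lem:subpoly} and
  elliptic estimates, each derivative of $\alpha$ and of $F/\|F\|$ is at most
  $t^{o(1)}$.  The tensors $\nabla\bar\omega$, $\nabla^2\bar\omega$ and $\Ric$
  are at most $t^{-1/2+o(1)}$.  In particular, the curvature takes values in
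  $\mathfrak{sp}(n)$ up to an error of this size.  Now
  $\langle F_+,\Delta_HF\rangle=\mu_+\|F\|^2$, so the Weitzenb\"ock
  formul\ae{} give
  \[
    \|\nabla\alpha\|^2\leqslant Ct^{-1/10},\qquad
    \|\nabla F_+\|^2\leqslant Ct^{-1/10}\|F\|^2 .
  \]
  By interpolation and the diameter bound, $|\alpha|$ and $|F_+|/\|F\|$ have
  oscillation $o(1)$.  Both are therefore bounded by $C'$.  Differentiating
  the quotient, we obtain
  \[
    |\mu_+'|\leqslant C\int|d\hat\beta|\bigl(|F_+||F|+\mu_+|\alpha|^2\bigr)
    \leqslant C'\mu_+\|\nabla\hat\beta\| .
  \]
  This holds at almost all large times with $\mu_+\leqslant t^{-1/10}$.  By
  \eqref{eq:length}, $\mu_+\geqslant t^{-1/10-o(1)}$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
  For each $n$ there is an $\eps(n)>0$ with the following property.  Let $M$
  be a compact $4n$-manifold and let $\omega$ be a closed $\eps(n)$-pinched
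  triple on $M$.
  \begin{enumerate}
  \item[{\rm(i)}] $M$ admits a hyperK\"ahler structure.  Its K\"ahler forms
    are joined to $\omega$ by a path of closed $C\eps(n)$-pinched triples.
  \item[{\rm(ii)}] If the classes $[\omega_a]$ are rational, then the flow
    \eqref{eq:flow} starting at $\omega$ exists for all time.  After pulling
    back by an isotopy, it converges smoothly to a cohomologous triple
    $\omega^\infty$.  The metric $g(\omega^\infty)$ is hyperK\"ahler and
    $\omega^\infty$ is parallel.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Choose $\eps(n)$ so that pinching implies $w\leqslant\eps^2/2$.  For~(ii),
  multiply $\omega$ by a large integer, so that it is integral and
  \eqref{eq:init} holds.  At a large time $t_1$ apply Lemma~\ref{lem:split} to
  $\alpha=\tau$, for which $\zeta=0$.  Then $\partial_t\omega=F+L_Z\omega$,
  where the exact triple $F=d\beta$ satisfies
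  \[
    \partial_tF=-dd^*F+d(T*F).
  \]
  Lemmas \ref{lem:subpoly} and~\ref{lem:spectral} give
  \[
    \frac d{dt}\|F\|^2\leqslant-\|d^*F\|^2+t^{-1/2+o(1)}\|F\|^2
    \leqslant-\tfrac12t^{-1/5}\|F\|^2 .
  \]
  So $\|F\|$ decays faster than any power of $t$.  By parabolic estimates and
  Lemma~\ref{lem:subpoly}, so does each $|\nabla^jF|$.

  Pull back by the flow of $-Z$.  The velocity of the resulting path is
  integrable in time, together with all its covariant derivatives.  The path
  therefore converges smoothly to a triple $\omega^\infty$ with
  $w\leqslant C\eps^2$.  By Lemma~\ref{lem:subpoly} the limit has $T=0$.
  Hence its nearest hyper-Hermitian triple $\bar\omega^\infty$ is parallel,
  that is, hyperK\"ahler.

  For~(i), add arbitrarily small closed forms to make the classes rational.
  Then follow the path from~(ii), and finally the segment from
  $\omega^\infty$ to~$\bar\omega^\infty$.
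\end{proof}

\section{Consequences and Comments}

By Theorem~\ref{thm:main}, every topological restriction on compact
hyperK\"ahler manifolds applies to closed pinched triples.  The decomposition
theorem \cite{Beauville} gives the first part of the following statement.

\begin{corollary}
  Let $\omega$ be a closed $\eps(n)$-pinched triple on a compact manifold $M$.
  \begin{enumerate}
  \item[{\rm(i)}] A finite cover of $M$ is diffeomorphic to the product of a
    torus $T^{4k}$ and irreducible holomorphic symplectic manifolds.  In
    particular, $\pi_1(M)$ is virtually Abelian.
  \item[{\rm(ii)}] If $[\omega_1]$ is rational, then $\omega_1$ is the
    K\"ahler form of a Ricci-flat K\"ahler metric.
  \end{enumerate}
\end{corollary}

\begin{proof}
  For (ii), perturb only $\omega_2$ and $\omega_3$ before running the flow.
  The polar decomposition of the parallel form $\omega_1^\infty$ gives a
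  K\"ahler structure with the same Levi-Civita connection as
  $g(\omega^\infty)$.  By Moser's theorem, $\omega_1$ is diffeomorphic
  to~$\omega_1^\infty$.
\end{proof}

Since the hypothesis of the theorem involves no bounds on derivatives, it
also covers structures of low regularity.

\begin{corollary}
  Suppose that a compact manifold has a continuous almost hyper-Hermitian
  structure whose K\"ahler forms are closed as currents.  Then it admits a
  smooth hyperK\"ahler metric.
\end{corollary}

\begin{proof}
  De Rham regularisation approximates the three forms uniformly by smooth
  closed forms.  These have $w$ arbitrarily small, so they are pinched with
  respect to the smooth structure~$\bar\omega$.
\end{proof}

All three forms are needed.  A primary Kodaira surface has a hyper-Hermitian
triple, in the sense of \S\ref{sec:prelim}, with $\omega_2$ and $\omega_3$
closed.  Its products with tori $T^{4k}$ have odd first Betti number.

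The constant $\eps(n)$ is not explicit, because Lemma~\ref{lem:gap} is proved
by compactness.  The natural candidate for a sharp hypothesis is that
$\sum y_a\omega_a$ should tame $\sum y_aI_a$ for every $y\in S^2$.  For
$n=1$ such triples are hypersymplectic in Donaldson's sense.  For
$n\geqslant2$ we do not know whether this condition suffices.

\end{document}
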